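\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\gB}{\gamma_{\mathrm{BRW}}}
\newcommand{\tB}{t_{\mathrm{BRW}}}
\newcommand{\tH}{t_{\mathrm{heat}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Total variation cutoff for Kac's walk on graphs}
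\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the worst-case total variation mixing time of Kac's walk on the sphere when collisions take place along the edges of a graph. Cutoff holds on every sequence of vertex-transitive graphs that has no subsequence of bounded-degree expanders. It occurs at the larger of two explicit times. One is \((7.783\ldots)\log n\), comes from a branching random walk, and does not depend on the graph. The other is read off from the heat kernel. The first is also the cutoff time on all regular graphs whose degree diverges, however slowly, and whose second eigenvalue is at most \(0.743\).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(G\) be a connected \(d\)-regular graph on a set \(V\) of \(n\) vertices, and let \(\sigma_{n-1}\) be the uniform law on the unit sphere of \(\R^V\). Kac's walk on \(G\) is the following process \((X_t)_{t\ge0}\) on the sphere. Each edge carries an independent Poisson clock of rate \(1/d\). When a clock rings, the two coordinates on that edge are rotated by an independent uniform angle. Thus each particle collides at rate one, and the complete graph gives Kac's original model. Write
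\[
 \mathsf d(t):=\sup_{x}\norm{\Pb_x(X_t\in\cdot)-\sigma_{n-1}}_{\TV},
 \qquad
 \tmix(\eps):=\inf\{t:\mathsf d(t)\le\eps\}.
\]
Let \(K\) be the adjacency matrix divided by \(d\), and let \(J=n^{-1}\one\one^\T\). Mean energies evolve by the heat semigroup \(P_t:=e^{-t(I-K)/2}\). We denote by \(\gamma\) the smallest positive eigenvalue of \((I-K)/2\), and set
\[
 Q_t:=P_t-J,\qquad h(t):=\max_{x\in V}\norm{Q_te_x}_2 .
\]
The two relevant times are
\[
 \tB:=\frac{\log n}{\gB},\qquad \tH:=\inf\{t:h(t)\le1/n\},
\]
where \(\gB\approx0.12848\) is defined in Section~\ref{sub:time}. All limits are taken along a sequence of graphs with \(n\to\infty\).

\begin{theorem}\label{thm:main}
Suppose that the graphs are vertex-transitive and that \(d/\gamma\to\infty\). Then, for every fixed \(\eps\in(0,1)\),
\[
 \tmix(\eps)=(1+o(1))\max\{\tB,\tH\}.
\]
\end{theorem}

The condition \(d/\gamma\to\infty\) fails only if some subsequence is a family of bounded-degree expanders. When the gap is large enough, no symmetry is needed.

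\begin{theorem}\label{thm:expander}
Suppose that the graphs are regular, that \(d\to\infty\), and that \(\liminf\gamma\ge\gB\). Then \(\tmix(\eps)=(1+o(1))\tB\) for every fixed \(\eps\in(0,1)\).
\end{theorem}

The spectral condition holds if the second eigenvalue of \(K\) is at most \(0.743\). In particular, Ramanujan graphs and random regular graphs of diverging degree have asymptotically the same mixing time as the complete graph.

\begin{remark}
We do not prove cutoff on expanders of fixed degree. Since \(d\) may diverge arbitrarily slowly, the theorems do determine \(\tmix(\eps)\) on the expanders of large fixed degree in either class, up to a factor that tends to one as \(d\to\infty\). We do not study the cutoff window.
\end{remark}

\subsection{The cutoff time}\label{sub:time}

Let \(U\sim\mathrm{Beta}(1/2,1/2)\) and \(m(\lambda):=\E[U^\lambda+(1-U)^\lambda]\). Start with a unit mass, and let each mass split at rate one in proportions \(U\) and \(1-U\). Let \(e^{-\mathsf B_L}\) be the largest mass at time \(L\). By a theorem of Biggins \cite{Big}, in the form given in \cite[Section~1.1]{JM},
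\begin{equation}\label{eq:speed}
 \frac{\E\mathsf B_L}{L}\longrightarrow\gB:=\sup_{\lambda>1}\frac{1-m(\lambda)}{\lambda}
 \qquad(L\to\infty).
\end{equation}
Throughout, \(p\) denotes the maximizer. The computation in \cite[Appendix~C]{JM} gives
\begin{equation}\label{eq:numerics}
 2.41<p<2.42,\qquad 0.1284<\gB<0.1285 .
\end{equation}

By the spectral theorem, \(h\) is log-convex, \(h(0)\le1\), and
\begin{equation}\label{eq:h}
 e^{-s}h(t)\le h(t+s)\le e^{-\gamma s}h(t),\qquad
 nh(t)^2\ge\tr Q_{2t}\ge e^{-2\gamma t}.
\end{equation}
On a transitive graph \(nh(t)^2=\tr Q_{2t}\). It follows from \eqref{eq:h} that \(\frac{\log n}{2\gamma}\le\tH\le\frac{\log n}{\gamma}\). We write
\begin{equation}\label{eq:tstar}
 t_*:=\max\{\tB,\tH\},\qquad \beta_*:=\frac{\log n}{t_*},
 \qquad\text{so that}\qquad
 \min\{\gB,\gamma\}\le\beta_*\le\min\{\gB,2\gamma\}.
\end{equation}

Here are some cases of Theorem~\ref{thm:main}. In each, one solves \(\tr Q_{2t}=1/n\).
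\begin{itemize}
\item On the Cartesian product of \(k\) equal complete graphs, with \(k\) fixed, \(\tH\sim(k+1)\log n\). The cutoff time is \((7.783\ldots)\log n\) for all \(k\le6\), and \((k+1)\log n\) for all \(k\ge7\).
\item On the hypercube \(\{0,1\}^k\), the cutoff time is \(\frac{\log2}{2}k^2\).
\item On the torus \(\mathbb Z_N^D\), with \(D\) fixed, it is \(\frac{D^2}{2\pi^2}N^2\log N\).
\end{itemize}
The first example exhibits a transition between a phase where mixing is limited by collisions and a phase where it is limited by heat conduction.

\subsection{Background and related work}

Kac introduced his walk as a model of a spatially homogeneous gas \cite{Kac}. Placing the particles on a graph turns it into a model of heat conduction. The squared coordinates then form the \(\mathrm{Beta}(1/2,1/2)\) version of the process of Kipnis, Marchioro and Presutti (KMP) \cite{KMP}.

On the complete graph, Pillai and Smith \cite{PS} found the order of the mixing time, following work of Smith \cite{Smith} on the KMP process. Jain and Mizgerd \cite{JM} proved cutoff from a coordinate vector after \(n\log n/(2\gB)\) collisions, which corresponds to time \(\tB\). They conjectured the same upper bound from every start. The continuous-time form of that conjecture is the simplest case of either theorem above. Their paper is our starting point: we use its energy chain, its gamma mixtures and \(\chi^2\) bound, its block argument for the lower bound, and its idea of tracking the \(p\)-th moment. Wasserstein cutoff for mean-field exchange models is proved in \cite{CQSmf}.

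Less is known on other graphs. Caputo, Labb\'e and Lacoin \cite{CLL} proved total variation cutoff on the segment for \(\mathrm{Beta}(\alpha,\alpha)\) updates with \(\alpha\ge1\), using monotonicity. The spectral gap on general graphs is studied in \cite{KQS,CQSgap}. Chen et al.\ \cite{Chen} bound the mixing time of the KMP process on any graph by \(O(\log n)\) times that of one particle. For the exclusion process, Hermon, Kozma and Salez \cite{HKS} prove cutoff on a wide class of graphs, which does not include expanders or the hypercube. Sharp results for the averaging process appear in \cite{QS,CQScube,CQSreg,YZ}. Yao and Zhang \cite{YZ} raise the question of total variation cutoff for Kac's walk on sparse expanders. Theorem~\ref{thm:expander} answers it for good expanders as soon as the degree is unbounded.

\subsection{Proof overview}

Before time \(\tB\), some vertex carries far too much energy. Before time \(\tH\), some average of the energies against the heat kernel is far too large. The second statement is easy in expectation. To obtain it with high probability, we show that a trace of the random evolution is concentrated, and then apply a Littlewood--Offord inequality to a randomly chosen start.

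For the upper bound, couple the energies with a stationary copy and let \(w_t\) be \(n\) times their difference. We show that the walk is mixed once two independent copies of \(w_t\) are nearly orthogonal, in the sense of an exponential moment. This holds for every start, because the energy vector is the gradient of a convex function of the logarithm of the stationary copy, which gives a formula for its density.

If \(\gamma\to0\), then \(w_t\) is itself small just after \(\tH\). Otherwise it need not be: on the complete graph, \(\E\norm{w_t}_2^2\) is large until time \(8\log n>\tB\). Mixing occurs earlier because the excess energy sits at unpredictable places. In \cite{JM} this is seen by permuting coordinates, which is not possible on a general graph. We instead write \(w_t\) as the terminal value of a martingale, and show that it suffices for its quadratic covariation matrix to be small in Hilbert--Schmidt norm.

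That matrix is essentially \(\int_0^tQ_{t-s}\diag(w_s^2)Q_{t-s}\,ds\). A history in which energy fragments for time \(s\) and then diffuses for time \(t-s\) should contribute \(ne^{-\gB s}h(t-s)\) to the amplitude. This is log-convex in \(s\), so one of the two pure histories dominates. This explains the maximum in Theorem~\ref{thm:main}. We make it rigorous by estimating all Schatten norms of the form \(\norm{\sum_xw_s(x)^2a_x}_{S_{p/2}}\) at once, since this family of estimates closes under Duhamel's formula.

\subsection{Notation}

Products, quotients and powers of vectors are coordinatewise, and \(\bar e:=\one/n\). We write \(\norm\cdot_{S_r}\) for the Schatten \(r\)-norm and \(\preceq\) for the positive semidefinite order. For a vector-valued martingale \(N\), the matrices \([N]\) and \(\langle N\rangle\) are its optional and predictable covariations. ``With high probability'' means with probability tending to one, and \(O_\Pb\) denotes a bound in probability. Constants \(C\) may depend on \(\eps\) and on \(\liminf\gamma\) when this is positive, but not on \(n\) or on the start.

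By passing to subsequences, we may assume that one of the following holds:
\begin{enumerate}
\item[(S)] the graphs are transitive and \(\gamma\to0\);
\item[(D)] \(d\to\infty\) and \(\liminf\gamma>0\).
\end{enumerate}
In case (S), \(t_*=\tH\) for large \(n\). In case (D), \(\beta_*\) is bounded below. Under the hypotheses of Theorem~\ref{thm:expander}, \(t_*\sim\tB\). Both theorems therefore amount to showing that \(\mathsf d((1-\eps)t_*)\to1\) and \(\mathsf d((1+\eps)t_*)\to0\) for small fixed \(\eps\).

\section{Auxiliary processes}

\subsection{The energy chain}

Let \(A_{xz}(U)\) be the matrix that replaces \((w(x),w(z))\) by \((U,1-U)(w(x)+w(z))\) and fixes the other coordinates. A collision on \(\{x,z\}\) applies \(A_{xz}(U)\), with \(U\sim\mathrm{Beta}(1/2,1/2)\), to the energy vector \(Y=X^2\). It also gives the two coordinates fresh uniform signs. Hence \(Y_t=M_tY_0\), where \(M_t\) is a product of such column-stochastic matrices. The stationary law is \(\pi=\mathrm{Dir}(1/2,\dots,1/2)\), and \(\sigma_{n-1}\) is obtained from \(\pi\) by attaching independent signs.

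Let \(\mathsf d_{\rm en}(t)\) be the supremum over probability vectors \(y\) of the distance between the law of \(M_ty\) and \(\pi\). Resampling the signs of the coordinates that have not collided shows that
\begin{equation}\label{eq:energy}
 \mathsf d_{\rm en}(t)\le\mathsf d(t)\le\mathsf d_{\rm en}(t)+ne^{-t}.
\end{equation}
Since \(t_*\ge7\log n\), it is enough to study \(\mathsf d_{\rm en}\). For \(Z\sim\pi\) we have
\begin{equation}\label{eq:dir}
 \E[nZ]=\one,\qquad \operatorname{Cov}(nZ)=\frac{2n}{n+2}(I-J),\qquad \E(nZ(x))^2\le3 .
\end{equation}
Writing \(Z\) as normalized independent gamma variables and using Bernstein's inequality, we get, for each fixed \(f\),
\begin{equation}\label{eq:bern}
 \Pb\bigl(|\ip f{nZ-\one}|>C\norm f_2\log n\bigr)\le n^{-2}.
\end{equation}

Let \(w_s=M_sw_0\), where \(w_0\) has sum zero. Its drift is \(-\frac12(I-K)w_s\), and its jump at a collision on \(\{x,z\}\) is
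\begin{equation}\label{eq:jump}
 \bigl(Uw(z)-(1-U)w(x)\bigr)(e_x-e_z).
\end{equation}
So \(N_s:=Q_{t-s}w_s\) is a martingale on \([0,t]\), with \(N_0=Q_tw_0\) and \(N_t=w_t\). The coefficient in \eqref{eq:jump} has mean square at most \(\frac12(w(x)^2+w(z)^2)\), and \((e_x-e_z)(e_x-e_z)^\T\preceq2(e_xe_x^\T+e_ze_z^\T)\). Therefore
\begin{equation}\label{eq:qv}
 \langle N\rangle_t\preceq\int_0^tQ_{t-s}\diag\bigl((I+K)w_s^2\bigr)Q_{t-s}\,ds .
\end{equation}

\subsection{A scale-vector representation}

Let \(Z_0\sim\pi\) be independent of the collisions, and put \(Z_t=M_tZ_0\). At a collision on \(\{x,z\}\), let \(B=Z(x)/(Z(x)+Z(z))\), evaluated just before the collision. Let \(H_t\) be the product of the row-stochastic matrices \(A_{xz}(B)^\T\), with later collisions on the left. The next lemma is the matrix form of the hidden temperature representation \cite{DFG,KQS}; compare \cite[Proposition~2.2]{JM}.

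\begin{lemma}\label{lem:hidden}
The variables \(B\) are independent \(\mathrm{Beta}(1/2,1/2)\) variables, independent of the clocks. The matrix \(H_t\) is independent of \(Z_t\), has the law of \(M_t^\T\), and satisfies \(M_t\diag(Z_0)=\diag(Z_t)H_t\).
\end{lemma}

\begin{proof}
Condition on the clocks. If one collision takes \(Z\) to \(Z'\), then comparing entries gives \(A_{xz}(U)\diag(Z)=\diag(Z')A_{xz}(B)^\T\). By the beta-gamma algebra, \((Z',B)\) has the same product law as \((Z,U)\). Induction gives the identity and the independence statements. Reversing the clocks in time gives the equality in law.
\end{proof}

For \(b\in(0,\infty)^V\), let \(F_b\) be the law of \(bZ/\ip bZ\) with \(Z\sim\pi\). We use \cite[Lemma~5.1]{JM}: if \(u,u'\) are independent copies of a random vector with \(\norm u_\infty\le1/2\), then
\begin{equation}\label{eq:chi}
 1+\chi^2\bigl(\E F_{\one+u}\,\Vert\,\pi\bigr)\le\E\prod_x\bigl(1-u(x)u'(x)\bigr)^{-1/2}.
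\end{equation}

On a transitive graph, the following quantities do not depend on the vertex \(v\):
\[
 W(s):=\E\norm{(I-J)H_se_v}_2^2,\qquad \mathcal E(s):=\E\ip{H_se_v}{(I-K)H_se_v}.
\]

\begin{lemma}\label{lem:W}
On transitive graphs, \(W(s)=\E\norm{M_s(e_v-\bar e)}_2^2\), and
\begin{equation}\label{eq:W}
 0\le\mathcal E(s)\le-4W'(s),\qquad W(s)\le h(s)^2+\int_0^sh(s-r)^2\mathcal E(r)\,dr .
\end{equation}
Moreover, \(\limsup_nh(L)\) and \(\limsup_nW(L)\) tend to zero as \(L\to\infty\).
\end{lemma}

\begin{proof}
The first claim follows by summing over \(v\), since \((I-J)H_s\) has the law of \((M_s(I-J))^\T\). The vector \(b=H_se_v\) has drift \(-\frac12(I-K)b\) and jumps \((b(x)-b(z))(Be_z-(1-B)e_x)\). Such a jump changes \(\norm{(I-J)b}_2^2\) by \(-(\frac14+\frac1{2n})(b(x)-b(z))^2\) on average. This gives the first part of \eqref{eq:W}. The second part is the \(L^2\) isometry for the martingale \(r\mapsto Q_{s-r}H_re_v\).

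Fix \(\eta>0\). We have \(h(L)^2\le\max_xP_{2L}(x,x)\le e^{-L}+1/d\), which is at most \(2\eta\) if \(d\ge1/\eta\) and \(L\) is large. Suppose that \(d<1/\eta\), and let \(f=P_Le_x\). Then \(\ip f{(I-K)f}\le1/L\), so values of \(f\) at adjacent vertices differ by at most \((\eta L)^{-1/2}\). If \(\max f>2\eta\) and \(L,n\) are large, then \(f\ge\eta\) on more than \(1/\eta\) vertices, which is impossible. So \(h(L)^2\le2\eta\) in this case too. Finally, \eqref{eq:W} gives \(\int_0^\infty\mathcal E\le4\), and hence \(LW(L)\le\int_0^LW\le5\int_0^Lh^2\).
\end{proof}

\section{The lower bound}

The lower bounds in both theorems follow from Propositions~\ref{prop:lowB} and~\ref{prop:lowH}.

\subsection{The largest fragment}

The argument here is that of \cite[Section~3]{JM}, except that we allow fragments to meet in some of the blocks.

\begin{proposition}\label{prop:lowB}
If \(d\to\infty\), then \(\mathsf d_{\rm en}((1-\eps)\tB)\to1\).
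\end{proposition}

\begin{proof}
Choose \(\eta>0\) with \((1-\eps)(\gB+3\eta)<\gB\). By \eqref{eq:speed}, fix \(L\) with \(\E\mathsf B_L\le(\gB+\eta)L\). Put \(\ell_v=-\log\norm{M_Le_v}_\infty\). By following the larger share at each collision, we see that \(\ell_v\) is dominated by \(\log2\) times a Poisson variable of mean \(L\).

When \(M_se_v\) has \(k\) nonzero entries, the edges inside its support ring at total rate at most \(k^2/d\). Apart from these edges, the entries split as in Section~\ref{sub:time}. The number of masses there is a Yule process, which has finite second moment. So we can couple \(\ell_v=\mathsf B_L\) outside an event of probability \(O_L(1/d)\). Thus \(\E\ell_v\le(\gB+2\eta)L\) for all \(v\) once \(n\) is large.

Start from a coordinate vector and cut time into \(k=\lceil(1-\eps)\tB/L\rceil\) blocks of length \(L\). The matrices are nonnegative. So in each block \(-\log\norm Y_\infty\) increases by at most a fresh copy of \(\ell_v\), where \(v\) is the current location of the maximum. These copies have bounded conditional variances. By Chebyshev's inequality, with high probability \(\norm{Y_{kL}}_\infty\ge e^{-(\gB+3\eta)kL}\ge n^{-1+c}\) for some \(c>0\). Under \(\pi\), the maximum is \(O(\log n/n)\) with high probability by \eqref{eq:bern}. Since \(\mathsf d_{\rm en}\) is nonincreasing, the claim follows.
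\end{proof}

\subsection{The heat kernel obstruction}

\begin{proposition}\label{prop:lowH}
Suppose that the graphs are transitive, that (S) or (D) holds, and that \(t_*=\tH\). Then \(\mathsf d_{\rm en}((1-\eps)t_*)\to1\).
\end{proposition}

We need the following estimate, which is proved at the end of Section~\ref{sec:moments}.

\begin{lemma}\label{lem:Wdecay}
For transitive graphs satisfying (S) or (D), and large \(n\), we have \(W(s)\le Ce^{-1.8\beta_*s}\) for all \(s\le t_*\).
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lowH}]
Let \(t=(1-\eps)t_*\) and \(\mathsf h=h(t)\). By \eqref{eq:h} and \eqref{eq:tstar},
\begin{equation}\label{eq:hlow}
 \mathsf h\ge n^{-1}e^{\gamma(t_*-t)}\ge n^{-1+\eps/2}.
\end{equation}

\paragraph{\bf Concentration of a trace.}
We claim that \(\tr(Q_tM_t)/(n\mathsf h^2)\to1\) in probability. By Lemma~\ref{lem:hidden} we may replace \(M_t\) by \(H_t\). The martingale \(\tr(Q_{2t-s}H_s)\) starts at \(n\mathsf h^2\), and its jump at a collision on \(\{x,z\}\) is
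\[
 \ip{H^\T(e_x-e_z)}{Q_{2t-s}(Be_z-(1-B)e_x)}.
\]
Fix \(L\). The rows of \(H\) are probability vectors, so for \(s\le L\) the jump is at most \(2h(t-s/2)^2\le2e^L\mathsf h^2\) in absolute value. For \(s>L\) we bound it by \(\norm{H^\T(e_x-e_z)}_2\,h(2t-s)\). Summing over edges,
\[
 \frac{\operatorname{Var}\tr(Q_tH_t)}{n^2\mathsf h^4}\le\frac{2Le^{2L}}n+\int_L^t\frac{h(2t-s)^2}{n\mathsf h^4}\,\mathcal E(s)\,ds .
\]
By \eqref{eq:h}, \eqref{eq:hlow} and \(2\gamma\ge\beta_*\), the fraction in the integral is at most \(ne^{-2\gamma(t_*-s)}\le e^{\beta_*s}\). Since \(W\) is nonincreasing, Lemma~\ref{lem:Wdecay} gives \(W(s)\le CW(L)^{1/4}e^{-1.35\beta_*s}\) for \(L\le s\le t\). Using \(\mathcal E\le-4W'\) and integrating by parts, we bound the integral by
\[
 4e^{\beta_*L}W(L)+4\beta_*\int_L^te^{\beta_*s}W(s)\,ds\le CW(L)^{1/4}.
\]
Letting \(n\to\infty\) and then \(L\to\infty\) proves the claim, by Lemma~\ref{lem:W}.

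\paragraph{\bf Choice of the start.}
Put \(f_v=Q_tM_t(e_v-\bar e)\). Then \(\norm{f_v}_\infty\le2\) and \(\sum_vf_v(v)=\tr(Q_tM_t)\). So, with high probability,
\begin{equation}\label{eq:avg}
 \frac1n\sum_v\norm{f_v}_\infty\ge\frac{\mathsf h^2}2 .
\end{equation}
Let \(k=\lceil3\log_2n\rceil\). For each \(0\le j\le k\), draw \(2^j\) independent uniform vertices and give each the weight \(2^{-j}/(k+1)\). List all these vertices and weights as \((v_i,\omega_i)\), so that \(\sum_i\omega_i=1\). With independent fair bits \(\xi_i\), take the start \(y=\bar e+\sum_i\xi_i\omega_i(e_{v_i}-\bar e)\). Then
\[
 Q_tY_t=Q_tM_t\bar e+\sum_i\xi_i\omega_if_{v_i}.
\]
Set \(\tau=\mathsf h^2/\log n\), and call \(i\) large if \(\omega_i\norm{f_{v_i}}_\infty\ge\tau/(k+1)\). Given \(M_t\), the number of large indices is a sum of independent indicators. Since \(\norm{f_v}_\infty/\tau\le2^k\), on the event \eqref{eq:avg} its mean is
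\[
 \frac1n\sum_v\ \sum_{j\ge0:\,2^j\le\norm{f_v}_\infty/\tau}2^j\ \ge\ \frac{\log n}2-1 .
\]
So there are at least \(\frac14\log n\) large indices with high probability.

Kleitman's theorem \cite{Kle} says that, given \(l\) vectors of norm at least one in a normed space, at most \(\binom l{\lfloor l/2\rfloor}\) of their subset sums lie in any set of diameter less than one. Apply it to the bits of the large indices, conditioning on everything else. With high probability,
\[
 \norm{Q_tY_t}_\infty\ge\frac{\tau}{3(k+1)}\ge\frac{c\,\mathsf h^2}{\log^2n}.
\]
By averaging, this also holds for some deterministic start. Under \(\pi\), \eqref{eq:bern} gives \(\norm{Q_tZ}_\infty\le C\mathsf h\log n/n\) with high probability. By \eqref{eq:hlow}, the two events are disjoint for large \(n\).
\end{proof}

\section{Moment estimates}\label{sec:moments}

From now on, fix \(\eps\in(0,1/5]\) and set
\[
 t:=(1+\eps)t_*,\qquad \beta:=(1+\tfrac\eps4)\frac{\log n}t,\qquad \beta_1:=(1+\tfrac\eps2)\frac{\log n}t .
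\]
Thus \(\beta<\beta_1<\beta_*\), and the ratios of these numbers depend only on \(\eps\). By \eqref{eq:h} and \eqref{eq:tstar}, \(h(t)\le n^{-1}e^{-\gamma\eps t_*}\le e^{-\beta_1t}\). Log-convexity extends this bound to earlier times:
\begin{equation}\label{eq:rates}
 h(r)\le e^{-\beta_1r}\quad(0\le r\le t),\qquad \gamma\ge\beta_1/2,\qquad ne^{-\beta t}=n^{-\eps/4}.
\end{equation}

\subsection{Graphs with vanishing gap}

In case (S) a second moment suffices. A related estimate for the averaging process is derived from Nash inequalities in \cite{QS}.

\begin{proposition}\label{prop:slow}
In case (S), \(W(s)\le2e^{-2\beta s}\) for all \(s\le t\) and large \(n\).
\end{proposition}

\begin{proof}
Let \(\Gamma=\int_0^te^{2\beta r}h(r)^2dr\) and \(D=\int_0^te^{2\beta r}\mathcal E(r)\,dr\). We have \(\beta\to0\). Substitute \(r=u/\beta\) in \(\Gamma\). The integrand tends to zero for each \(u>0\) by Lemma~\ref{lem:W}, and it is at most \(e^{-2(\beta_1/\beta-1)u}\) by \eqref{eq:rates}. So \(\beta\Gamma\to0\). By \eqref{eq:W}, for \(s\le t\),
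\[
 e^{2\beta s}W(s)+\frac14\int_0^se^{2\beta r}\mathcal E(r)\,dr\le1+2\beta\int_0^te^{2\beta r}W(r)\,dr\le1+2\beta\Gamma(1+D).
\]
Taking \(s=t\) gives \(D\le5\) for large \(n\). The right side is then at most \(2\).
\end{proof}

\subsection{Matrix fields}

We now assume (D), so that \(\beta_1-\beta\) and \(\gB-\beta_1\) are bounded below and \(t=O(\log n)\). Put
\[
 q:=p/2,\qquad \vartheta:=1-1/q,\qquad \kappa:=2\beta_1-1/4,\qquad \kappa_+:=\max\{\kappa,0\}.
\]
By \eqref{eq:numerics}, \(\vartheta>0.17\) and \(\beta_1<0.1285\). Together with \(\gamma\ge\beta_1/2\) and \(\eps\le1/5\), this gives
\begin{equation}\label{eq:kappa}
 \kappa_+\le0.0545\,\beta_1\le\beta,\qquad e^{\kappa_+t}\le n^{0.06},\qquad \kappa-\tfrac32\gamma\vartheta\le1.8725\,\beta_1-\tfrac14\le-0.009 .
\end{equation}

A \emph{field} is a nonzero family \(a=(a_x)_{x\in V}\) of positive semidefinite matrices of a common size. For \(\nu\in\R^V\) and a nonnegative \(V\times V\) matrix \(A\), write
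\[
 a(\nu):=\sum_x\nu(x)a_x,\qquad (Aa)_x:=\sum_zA(x,z)a_z .
\]
If \(A\) is symmetric, then \(a(A\nu)=(Aa)(\nu)\). For a random matrix \(\Xi\), let \(\tn\Xi:=(\E\norm\Xi_{S_q}^q)^{1/q}\).

Let \(\mathsf X(w)\) be the block column with blocks \(w(x)a_x^{1/2}\). Then \(a(ww')=\mathsf X(w)^\T\mathsf X(w')\). Hence \(\norm{a(w^2)}_{S_q}^{1/2}=\norm{\mathsf X(w)}_{S_p}\) is a seminorm in \(w\), and H\"older's inequality gives
\begin{equation}\label{eq:cs}
 \tn{a(ww')}\le\tn{a(w^2)}^{1/2}\,\tn{a(w'^2)}^{1/2}.
\end{equation}

\begin{lemma}\label{lem:mart}
Let \(N\) be a compensated sum of bounded jumps occurring at bounded rate, with \(N_0=0\). If \(N\) is matrix-valued, then
\begin{equation}\label{eq:type}
 \tn{N_s}^q\le2\,\E\sum_{r\le s}\norm{\Delta N_r}_{S_q}^q .
\end{equation}
If \(N\) takes values in \(\R^V\), and \(\nu\) is the diagonal of \(\langle N\rangle_s\), then for every field \(a\),
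\begin{equation}\label{eq:ros}
 \tn{a(N_s^2)}\le C\,\tn{a(\nu)}+C\Bigl(\E\sum_{r\le s}\norm{a((\Delta N_r)^2)}_{S_q}^q\Bigr)^{1/q},
\end{equation}
where \(C\) is an absolute constant.
\end{lemma}

\begin{proof}
We apply discrete inequalities to the increments along a partition of \([0,s]\), and let the mesh tend to zero.

Since \(1<q<2\), McCarthy's inequality \cite{McC} gives \(\norm{A+B}^q+\norm{A-B}^q\le2\norm A^q+2\norm B^q\) in \(S_q\). If \(A\) is fixed and \(B\) is centered, then \(\E\norm{A-B}^q\ge\norm A^q\), so \(\E\norm{A+B}^q\le\norm A^q+2\E\norm B^q\). Iterating proves \eqref{eq:type}.

The noncommutative Burkholder inequality of Junge and Xu \cite{JX} states that matrix martingale differences \(D_k\) satisfy
\[
 \E\Bigl\lVert\sum_kD_k\Bigr\rVert_{S_p}^p\le C_p\Bigl(\sum_k\E\norm{D_k}_{S_p}^p+\E\Bigl\lVert\sum_k\E_{k-1}D_k^\T D_k\Bigr\rVert_{S_q}^q+\E\Bigl\lVert\sum_k\E_{k-1}D_kD_k^\T\Bigr\rVert_{S_q}^q\Bigr).
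\]
Apply it to \(\mathsf X(N)\). The first square function is \(a(\nu)\). The second has blocks \(\langle N\rangle_s(x,z)\,a_x^{1/2}a_z^{1/2}\), so it is the Schur product of \(\mathsf X(\sqrt\nu)\mathsf X(\sqrt\nu)^\T\) with a correlation matrix. Schur multiplication by a correlation matrix contracts all Schatten norms. So the second square function has norm at most \(\norm{a(\nu)}_{S_q}\).
\end{proof}

Call a \(V\times V\) matrix \emph{invariant} if it commutes with every automorphism of \(G\). Let \(\mathcal D_\sigma\) be the set of invariant doubly stochastic matrices \(D\) with \(\norm{D-J}_{\rm op}\le e^{-3\gamma\sigma/4}\). We measure a field by
\[
 [a]_s:=\sup_{0\le\sigma\le s}\ \sup_{D\in\mathcal D_\sigma}\ e^{\kappa\sigma}\max_x\norm{(Da)_x}_{S_q}.
\]
This is nondecreasing in \(s\) and at least \(\max_x\norm{a_x}_{S_q}\). Let \(R_\sigma:=e^{-\sigma/4}P_{3\sigma/4}\). Since \(P_{3\sigma/4}\in\mathcal D_\sigma\) and \(\mathcal D_{\sigma'}\mathcal D_\sigma\subseteq\mathcal D_{\sigma+\sigma'}\),
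\begin{equation}\label{eq:Ra}
 [R_{s-r}a]_r\le e^{-2\beta_1(s-r)}[a]_s\qquad(r\le s).
\end{equation}
If \(A\) is symmetric, invariant and nonnegative, with row sums at most \(c\), then increasing its diagonal turns \(A/c\) into an element of \(\mathcal D_0\). Hence
\begin{equation}\label{eq:Aa}
 [Aa]_s\le c\,[a]_s .
\end{equation}

\subsection{The main estimate}

The next proposition does not use transitivity.

\begin{proposition}\label{prop:dense}
Assume (D), and let \(n\) be large. Let \(w_s=M_sw_0\), where \(w_0\) is deterministic, has sum zero, and satisfies \(\norm{w_0}_1\le1\). Then, for all \(s\le t\) and all fields \(a\),
\[
 \bigl(\E\norm{w_s}_p^p\bigr)^{1/q}\le Ce^{-2\beta s},\qquad \tn{a(w_s^2)}\le Ce^{-2\beta s}[a]_s .
\]
\end{proposition}

\begin{proof}
Write \(g_s=w_s^2\). Let \(\Phi,\Psi,\Psi'\) be the smallest constants such that, for all \(s\le t\) and all \(a\),
\[
 \bigl(\E\norm{w_s}_p^p\bigr)^{1/q}\le\Phi e^{-2\beta s},\quad
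 \tn{a(g_s)}\le\Psi e^{-2\beta s}[a]_s,\quad
 \tn{a((Kw_s)^2)}\le\Psi'e^{-2\beta s}[a]_s .
\]
They are finite because \(\norm{w_s}_1\le1\). We prove three inequalities among them.

\paragraph{\bf The squared field.}
Since \(\E U^2=3/8\), the drift of \(g\) is
\[
 \tfrac38(g+Kg+2w\,Kw)-g=-\tfrac14g-\tfrac38(I-K)g+\tfrac34w\,Kw .
\]
The linear part generates \(R_\sigma\). By Duhamel's formula,
\[
 a(g_s)=(R_sa)(g_0)+\frac34\int_0^s(R_{s-r}a)(w_r\,Kw_r)\,dr+\Xi ,
\]
where \(\Xi\) is the compensated sum of the jumps \((R_{s-r}a)(\Delta g_r)\). By \eqref{eq:Ra}, the first term has norm at most \(e^{-2\beta_1s}[a]_s\). By \eqref{eq:cs} and \eqref{eq:Ra}, the integrand has norm at most \((\Psi\Psi')^{1/2}e^{-2\beta r-2\beta_1(s-r)}[a]_s\). A collision on \(\{x,z\}\) has \(\norm{\Delta g}_1\le3(g(x)+g(z))\), so \eqref{eq:type} gives
\[
 \tn\Xi^q\le C[a]_s^q\int_0^se^{-p\beta_1(s-r)}\,\E\norm{w_r}_p^p\,dr\le C\bigl(\Phi e^{-2\beta s}[a]_s\bigr)^q .
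\]
Thus \(\Psi\le1+C(\Psi\Psi')^{1/2}+C\Phi\), and so
\begin{equation}\label{eq:one}
 \Psi\le C(1+\Phi+\Psi').
\end{equation}

\paragraph{\bf The local average.}
Let \(A_r\) be the entrywise square of the symmetric matrix \(KQ_r\). Its row sums are \(\norm{KQ_re_x}_2^2\le c(r):=\min\{e^{-2\beta_1r},1/d\}\). Since \(d\to\infty\), dominated convergence gives
\begin{equation}\label{eq:small}
 \int_0^\infty c(r)e^{2\beta r}\,dr+\int_0^\infty\bigl(c(r)e^{2\beta r}\bigr)^q\,dr\longrightarrow0 .
\end{equation}
The vector \(Kw_s\) is the terminal value of the martingale \(r\mapsto KQ_{s-r}w_r\). For every \(x\) and \(r\le s\),
\[
 \norm{a((KQ_re_x)^2)}_{S_q}=\norm{(A_ra)_x}_{S_q}\le c(r)[a]_s .
\]
By the seminorm property, the initial value of the martingale contributes at most \(c(s)[a]_s\). By \eqref{eq:jump}, the jump term in \eqref{eq:ros} is at most
\[
 C[a]_s\Bigl(\int_0^sc(s-r)^q\,\E\norm{w_r}_p^p\,dr\Bigr)^{1/q}\le o(1)\,\Phi e^{-2\beta s}[a]_s .
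\]
By \eqref{eq:qv}, the diagonal \(\nu\) of the predictable covariation is at most \(\int_0^sA_{s-r}(I+K)g_r\,dr\) in each coordinate. Using \eqref{eq:Aa} twice,
\[
 \tn{a(\nu)}\le\int_0^s\tn{((I+K)A_{s-r}a)(g_r)}\,dr\le2\Psi[a]_s\int_0^sc(s-r)e^{-2\beta r}\,dr\le o(1)\,\Psi e^{-2\beta s}[a]_s .
\]
Both factors \(o(1)\) come from \eqref{eq:small}, and do not depend on \(a\), \(s\) or \(w_0\). We conclude that
\begin{equation}\label{eq:two}
 \Psi'\le C+o(1)(\Phi+\Psi).
\end{equation}

\paragraph{\bf The \(p\)-th moment.}
For every \(\eta>0\) and all real \(u,v\),
\[
 |u+v|^p\le(1+\eta)(|u|^p+|v|^p)+C_\eta|u|^{p-2}v^2 .
\]
Indeed, the first term on the right suffices unless \(|u|\) and \(|v|\) are comparable, and then the second does. A collision on \(\{x,z\}\) changes \(\norm w_p^p\) on average by \(m(p)|w(x)+w(z)|^p-|w(x)|^p-|w(z)|^p\). Since \(1-m(p)=p\gB\), the drift of \(\norm w_p^p\) is at most
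\[
 -(p\gB-\eta)\norm w_p^p+C_\eta\ip{|w|^{p-2}}{Kg}\le-p\beta_1\norm w_p^p+C\norm{Kg}_q^q .
\]
Here we chose \(\eta=p(\gB-\beta_1)/2\) and used Young's inequality. Now \(\norm{Kg}_q=\norm{a^K(g)}_{S_q}\) for the field \(a^K_x:=\diag(Ke_x)\). Integrating the drift inequality gives
\begin{equation}\label{eq:three}
 \Phi\le C+C[a^K]_t\,\Psi .
\end{equation}

It remains to show that \([a^K]_t\to0\). For \(D\in\mathcal D_\sigma\), the diagonal of \((Da^K)_x\) is a row \(\mu\) of \(DK\). This is a probability vector with entries at most \(1/d\), so \(\norm\mu_q\le d^{-\vartheta}\). Also \(\norm\mu_2^2\le1/n+e^{-3\gamma\sigma/2}\), and interpolation between \(\ell^1\) and \(\ell^2\) gives \(\norm\mu_q\le\norm\mu_2^{2\vartheta}\). By \eqref{eq:kappa},
\[
 [a^K]_t\le\sup_{\sigma\le t}\min\bigl\{e^{\kappa\sigma}d^{-\vartheta},\ n^{-0.11}+e^{-0.009\sigma}\bigr\}\longrightarrow0 .
\]
Inserting \eqref{eq:two} and \eqref{eq:three} into \eqref{eq:one} yields \(\Psi\le C+o(1)\Psi\). Hence \(\Psi\) and \(\Phi\) are bounded.
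\end{proof}

The scalar field \(a_x=1\) has \([a]_s\le e^{\kappa_+s}\). So in the setting of Proposition~\ref{prop:dense},
\begin{equation}\label{eq:l2}
 \E\norm{w_s}_2^2\le Ce^{-(2\beta-\kappa_+)s}\qquad(s\le t).
\end{equation}

\subsection{The covariation matrix}

\begin{proposition}\label{prop:cov}
Assume (D), and that either the graphs are transitive or \(\liminf\gamma\ge\gB\). Let \(w_s=nM_s(y-Z_0)\) and \(N_s=Q_{t-s}w_s\). Then, uniformly over probability vectors \(y\),
\[
 \E\norm{w_t}_2^2\le Cn^{0.06},\qquad \E\norm{w_t}_p^p\to0,\qquad \tn{[N]_t+\langle N\rangle_t}\to0 .
\]
\end{proposition}

\begin{proof}
Condition on \(Z_0\) and apply Proposition~\ref{prop:dense} to \(w_s/(2n)\). The first two claims follow from it and from \eqref{eq:l2}, using \eqref{eq:rates} and \eqref{eq:kappa}. The martingale \([N]-\langle N\rangle\) has jumps \(\Delta N\,\Delta N^\T\). So \eqref{eq:type} gives
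\[
 \tn{[N]_t-\langle N\rangle_t}^q\le C\int_0^th(t-s)^p\,\E\norm{w_s}_p^p\,ds\le Ct\,n^{-p\eps/4}\to0 .
\]
By \eqref{eq:qv} and \(t=O(\log n)\), it now suffices to prove that
\begin{equation}\label{eq:goal}
 \tn{Q_r\diag((I+K)w_s^2)Q_r}\le Cn^{-\eps/4}\qquad\text{whenever }r+s=t .
\end{equation}
If \(\liminf\gamma\ge\gB\), then \(\gamma\ge\beta\) for large \(n\), and the left side is at most \(2e^{-2\gamma r}(\E\norm{w_s}_p^p)^{1/q}\le Cn^2e^{-2\beta t}\). This proves \eqref{eq:goal} in that case.

Suppose that \(G\) is transitive, and let \(a_x=Q_re_xe_x^\T Q_r\). The matrix in \eqref{eq:goal} is \(((I+K)a)(w_s^2)\), so its norm is at most \(Cn^2e^{-2\beta s}[a]_s\). The average of the field is \(\bar a=Q_{2r}/n\). Fix \(D\in\mathcal D_\sigma\). The matrices \((Da)_x-\bar a\) have trace norm at most \(2h(r)^2\), and
\[
 \sum_x\norm{(Da)_x-\bar a}_{S_2}^2\le\norm{D-J}_{\rm op}^2\sum_x\norm{a_x}_{S_2}^2\le e^{-3\gamma\sigma/2}\,nh(r)^4 .
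\]
Because \(D\) is invariant and \(G\) is transitive, all terms on the left are equal. Interpolating between \(S_1\) and \(S_2\), we get \(\norm{(Da)_x-\bar a}_{S_q}\le2e^{-3\gamma\vartheta\sigma/2}h(r)^2\). By \eqref{eq:kappa},
\[
 [a]_s\le2h(r)^2+e^{\kappa_+s}\norm{\bar a}_{S_q},\qquad \norm{\bar a}_{S_q}=n^{-\vartheta}h(qr)^{2/q}.
\]
The first term contributes at most \(Cn^2e^{-2\beta t}=Cn^{-\eps/2}\) to \eqref{eq:goal}. If \(qr\le t\), then the second term is at most \(n^{-0.11}e^{-2\beta_1r}\), and the same bound applies.

If \(qr>t\), then \eqref{eq:h} and \eqref{eq:rates} give \(h(qr)\le e^{-\beta_1t-\gamma(qr-t)}\le e^{-\beta_1(t+qr)/2}\). Hence
\[
 \norm{\bar a}_{S_q}\le n^{-\vartheta-1/q}e^{-\beta r}=n^{-1}e^{-\beta r}.
\]
Since \(\kappa_+\le\beta\), the second term contributes at most \(Cne^{-\beta t}=Cn^{-\eps/4}\). This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Wdecay}]
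Take \(\eps=1/10\) in this section. Then \(2\beta\ge1.86\beta_*\) and \(\kappa_+\le0.06\beta_*\). In case (S), apply Proposition~\ref{prop:slow}. In case (D), apply \eqref{eq:l2} to \(w_0=(e_v-\bar e)/2\) and use Lemma~\ref{lem:W}.
\end{proof}

\section{From moment estimates to total variation}

Write \(H=H_t\), \(Z=Z_t\), and \(w^y=n(M_ty-Z)\). Primes denote independent copies. The following criterion holds on any graph and from any start.

\begin{proposition}\label{prop:criterion}
Let \(y=y_n\) be probability vectors and \(w=w^y\). Suppose that
\begin{enumerate}
\item[(i)] \(\max_v\E\norm{w^{e_v}}_2^2=O(n^{1/5})\);
\item[(ii)] there are \(\eta_n\to0\) and events \(\Omega\) with \(\Pb(\Omega)\to1\), on which \(\norm w_4\le\eta_n\), such that
\[
 \limsup_{n\to\infty}\E\bigl[e^{\ip w{w'}/2};\,\Omega\cap\Omega'\bigr]\le1 .
\]
\end{enumerate}
Then the total variation distance between the law of \(Y:=M_ty\) and \(\pi\) tends to zero.
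\end{proposition}

\begin{proof}
We show that, given \(H\), the law of \(Y\) is close to some \(F_{\one+u}\), where \(u\) is essentially a conditional expectation of \(w\).

\paragraph{\bf The scale vectors.}
Define \(u_v\) by \(\one+u_v=nHe_v/\norm{He_v}_1\). It has sum zero and depends only on \(H\). Let \(\delta_v=\ip{u_v}Z\) and \(Y^v=M_te_v\). By Lemma~\ref{lem:hidden}, the probability vector \(Y^v\) is proportional to \(Z\,(He_v)\). Hence
\[
 Y^v=\frac{Z(\one+u_v)}{1+\delta_v},\qquad w^{e_v}=\frac{nZ(u_v-\delta_v\one)}{1+\delta_v}.
\]
Since \(Z\) is independent of \(H\), \eqref{eq:dir} gives \(\E[(1+\delta_v)w^{e_v}\mid H]=\frac n{n+2}u_v\). Also \(\E[(1+\delta_v)^2\mid H]\le3\), because \(1+\delta_v\) is a convex combination of the \(nZ(x)\). By Cauchy--Schwarz, (i) and \eqref{eq:dir}, uniformly in \(v\),
\begin{equation}\label{eq:uv}
 \E\norm{u_v}_2^2=O(n^{1/5}),\qquad \E\delta_v^2=O(n^{-9/5}).
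\end{equation}
In particular \(\max_v|\delta_v|\le1/2\) with high probability. Put
\[
 u=\sum_vy(v)u_v,\qquad b=\one+u,\qquad \rho=\frac YZ,\qquad \lambda=\sum_v\frac{y(v)}{1+\delta_v}.
\]
Then \(\rho-\lambda b=\sum_vy(v)\bigl((1+\delta_v)^{-1}-\lambda\bigr)u_v\). Cauchy--Schwarz and \eqref{eq:uv} give
\begin{equation}\label{eq:rho}
 |\lambda-1|=O_\Pb(n^{-9/10}),\qquad \norm{\rho-\lambda b}_2=O_\Pb(n^{-4/5}),\qquad \norm{\rho-b}_2=O_\Pb(n^{-2/5}).
\end{equation}

We have \(w=nZ(\rho-\one)\), and \(\norm{nZ}_\infty=O_\Pb(\log n)\). After enlarging \(\eta_n\) and shrinking \(\Omega\), which preserves (ii), we may assume that \(\norm{w-nZu}_2\le\eta_n\) on \(\Omega\). Define
\[
 \hat u:=\E[w\mid H,\Omega],\qquad \zeta:=\E[nZ-\one\mid H,\Omega],
\]
both being zero if \(\Pb(\Omega\mid H)=0\). Then \(\norm{\hat u}_4\le\eta_n\), and \(\norm{\hat u-u(\one+\zeta)}_2\le\eta_n\) whenever \(\Pb(\Omega\mid H)>0\). For a unit vector \(f\), the variable \(\ip f{nZ-\one}\) has conditional mean zero and variance at most \(2\) given \(H\). Applying Cauchy--Schwarz on \(\Omega^c\), we find
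\[
 \norm\zeta_2\le\frac{\sqrt{2\,\Pb(\Omega^c\mid H)}}{\Pb(\Omega\mid H)}\longrightarrow0
\]
in probability. Therefore, in probability,
\begin{equation}\label{eq:uhat}
 \norm u_\infty\to0,\qquad \norm{\hat u-u}_2\to0 .
\end{equation}

\paragraph{\bf The conditional density.}
Fix \(H\), and write \(Z=e^\theta/\ip\one{e^\theta}\) with \(\theta\perp\one\). Then \(Y=\nabla\phi(\theta)\) for the convex function
\[
 \phi(\theta)=\sum_vy(v)\log\ip{\one+u_v}{e^\theta}.
\]
Its Hessian is
\[
 \diag(Y)-YY^\T-\diag(\sqrt Y)\,A\,\diag(\sqrt Y),\qquad
 A:=\sum_vy(v)\Bigl(\frac{Y^v-Y}{\sqrt Y}\Bigr)\Bigl(\frac{Y^v-Y}{\sqrt Y}\Bigr)^{\!\T}.
\]
As \(A\sqrt Y=0\), the determinant of the Hessian on \(\one^\perp\) is \(n\det(I-A)\prod_xY(x)\). Likewise, \(\theta\mapsto Z\) has Jacobian \(n\prod_xZ(x)\). By convexity, \(\nabla\phi\) is injective on the open set \(\{\tr A<1\}\), where the Hessian is nondegenerate. The part of the law of \(Y\) that comes from this set therefore has density
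\[
 \det(I-A)^{-1}\prod_x\rho(x)^{-1/2}
\]
with respect to \(\pi\). When \(b>0\), the density of \(F_b\) at the same point is \(\ip Y{1/b}^{-n/2}\prod_xb(x)^{-1/2}\). Write \(\rho=\lambda b(\one+z)\). If \(\norm z_\infty\le1/2\), the logarithm of the ratio of the two densities is
\[
 \frac n2\log(1+\ip Zz)-\frac12\sum_x\log(1+z(x))-\log\det(I-A)\le\frac{\ip{nZ-\one}z+\norm z_2^2}2-\log(1-\tr A).
\]
By \eqref{eq:rho} and \eqref{eq:uhat}, \(\norm z_2=O_\Pb(n^{-4/5})\), while \(\norm{nZ-\one}_2=O_\Pb(n^{1/2})\). Also \(\min\rho\ge1/2\) with high probability. Bounding a variance by a second moment twice, we get, with high probability,
\[
 \tr A\le\sum_{v,x}y(v)\frac{(Y^v(x)-Z(x))^2}{Y(x)}\le8\sum_{v,x}y(v)Z(x)u_v(x)^2=O_\Pb(n^{-4/5}).
\]
So for each \(\eta>0\), the event \(\mathcal G\) that \(b>0\), \(\tr A<1\) and the ratio is at most \(e^\eta\) has high probability. For every measurable set \(S\) we have \(\Pb(Y\in S,\,\mathcal G\mid H)\le e^\eta F_b(S)\). It follows that the distance between the conditional law of \(Y\) and \(F_b\) tends to zero in probability.

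\paragraph{\bf The \(\chi^2\) estimate.}
Pinsker's inequality for products of gamma laws gives \(\norm{F_b-F_{\tilde b}}_{\TV}\le C\norm{b-\tilde b}_2\) for vectors with entries in \([1/2,3/2]\). By \eqref{eq:uhat}, we may replace \(F_b\) by \(F_{\one+\hat u}\). Conditioning on \(\Omega\) changes the law of \(H\) by at most \(\Pb(\Omega^c)\). So the law of \(Y\) is within \(o(1)\) of \(\mu:=\E[F_{\one+\hat u}\mid\Omega]\).

We use \eqref{eq:chi}, the bound \(-\log(1-x)\le x+x^2\) for \(|x|\le1/2\), and \(\norm{\hat u}_4\le\eta_n\). Together with Jensen's inequality given \((H,H')\), they yield
\[
 1+\chi^2(\mu\Vert\pi)\le e^{\eta_n^4/2}\,\E\bigl[e^{\ip{\hat u}{\hat u'}/2}\mid\Omega\cap\Omega'\bigr]\le e^{\eta_n^4/2}\,\E\bigl[e^{\ip w{w'}/2}\mid\Omega\cap\Omega'\bigr].
\]
By (ii), \(\chi^2(\mu\Vert\pi)\to0\), which completes the proof.
\end{proof}

To verify (ii) we use the following lemma. Its proof is an instance of the method of mixtures \cite{dlP}.

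\begin{lemma}\label{lem:overlap}
Let \(0<\eta\le1/2\). Let \(w\) be a random vector and \(\Sigma\) a random positive semidefinite matrix such that
\begin{equation}\label{eq:subg}
 \E\exp\bigl\{\ip fw-\tfrac12\ip f{\Sigma f}\bigr\}\le e^\eta\qquad\text{for all }f\in\R^V .
\end{equation}
If \(\norm\Sigma_{S_2}\le\eta\) on an event \(\Omega\), then \(\E[e^{\ip w{w'}/2};\,\Omega\cap\Omega']\le e^{2\eta}\).
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:subg} with \(f=w'\), the expectation is at most
\[
 e^{\eta/2}\,\E\bigl[e^{\ip{w'}{\Sigma w'}/2};\,\Omega\cap\Omega'\bigr]^{1/2}.
\]
Fix \(\Sigma\) with \(\norm\Sigma_{S_2}\le\eta\), and put \(z=\Sigma^{1/2}w'\) and \(\Lambda=\Sigma^{1/2}\Sigma'\Sigma^{1/2}\). Apply \eqref{eq:subg} to \((w',\Sigma')\), and average over a centered Gaussian \(f\) with covariance \(2\Sigma\). This gives
\[
 \E\bigl[\det(I+2\Lambda)^{-1/2}\exp\ip z{(I+2\Lambda)^{-1}z}\bigr]\le e^\eta .
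\]
On \(\Omega'\) we have \(\tr\Lambda\le\eta^2\), so the integrand is at least \(\exp\{-\eta^2+\norm z_2^2/2\}\). Hence \(\E[e^{\ip{w'}{\Sigma w'}/2};\Omega']\le e^{\eta+\eta^2}\), and the lemma follows.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:expander}]
Let \(t=(1+\eps)t_*\), and let \(y=y_n\) be arbitrary. We check the hypotheses of Proposition~\ref{prop:criterion}.

In case (S), write \(y-Z_0=\sum_v(y(v)-Z_0(v))(e_v-\bar e)\). By Lemma~\ref{lem:W} and Proposition~\ref{prop:slow},
\[
 \E\norm{w^y}_2^2\le4n^2W(t)\le8n^{-\eps/2}
\]
for every \(y\). So (i) holds, and (ii) holds with \(\Omega=\{\norm w_2\le n^{-\eps/8}\}\).

In case (D), (i) is part of Proposition~\ref{prop:cov}. Let \(N\) be the martingale defined there, so that \(N_t=w\). For every \(f\), the process
\[
 \exp\bigl\{\ip f{N_s-N_0}-\tfrac12\ip f{([N]_s+\langle N\rangle_s)f}\bigr\}
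\]
is a supermartingale. Indeed, a jump of \(\ip fN\) of size \(x\) contributes \(e^{x-x^2/2}-1-x-x^2/2\le0\) to its relative drift; this is the inequality of Bercu and Touati \cite{BT}. Moreover \(\ip f{N_0}\le\eta/2+\ip f{N_0}^2/(2\eta)\). Hence \eqref{eq:subg} holds with
\[
 \Sigma=[N]_t+\langle N\rangle_t+\eta^{-1}N_0N_0^\T .
\]
We have \(\norm{N_0}_2\le2nh(t)\le2n^{-\eps/2}\). Also \(\norm\cdot_{S_2}\le\norm\cdot_{S_q}\) and \(\norm\cdot_4\le\norm\cdot_p\). By Proposition~\ref{prop:cov}, if \(\eta=\eta_n\) tends to zero slowly enough, then
\[
 \Omega=\{\norm\Sigma_{S_2}\le\eta_n,\ \norm w_4\le\eta_n\}
\]
has high probability. Lemma~\ref{lem:overlap} now gives (ii).

Since the starts \(y_n\) were arbitrary, \(\mathsf d_{\rm en}(t)\to0\). By \eqref{eq:energy}, \(\mathsf d((1+\eps)t_*)\to0\).
\end{proof}

\end{document}
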